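# Bulk universality and Debye screening for the two-dimensional Coulomb gas with 0 < β ≤ 2

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the two-dimensional Coulomb gas at inverse temperature $0<\beta\le2$, where $\beta=2$ is the Ginibre ensemble. We prove that its local statistics at a bulk point converge to a point process $P$ which depends neither on the point nor on the confining potential. Covariances of smooth local observables under $P$ decay exponentially, at least at the Debye rate $\kappa=\sqrt{2\pi\beta}$, and $P$ satisfies a Poincaré inequality with optimal constant $\kappa^{-2}$. We also show that $P$ is the only minimizer of the Leblé–Serfaty free energy. The proofs rest on a Weitzenböck formula for $(0,1)$-forms over the configuration space, localized in the position of one particle, and on a spectral gap estimate which is stable under bounded changes of the external field.

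## 1 Introduction

Let $\Gamma$ be the space of locally finite point configurations in the complex plane. The Coulomb gas, or one-component plasma, with $N$ particles in a potential $Q$ is the probability measure on $\Gamma$ given by

$$
\frac1Z\prod_{i<j}|z_i-z_j|^\beta\prod_{i=1}^N e^{-\beta NQ(z_i)}\,dz_i. \tag{1.1}
$$

As $N\to\infty$, the particles fill a compact set, the droplet, with density $N\Delta Q/2\pi$. Two long-standing problems concern the scale of the distance between neighbouring particles. *Bulk universality* asks whether the gas converges on this scale to a limit independent of $Q$. *Debye screening* asks whether the correlations of the limit decay exponentially, in spite of the logarithmic interaction. We refer to [Se] for background.

For $\beta=2$ the gas is determinantal and both answers are known [Gi, AHM, Be]. On the real line, universality holds for all $\beta$ [BEY]. In the plane, the results for general $\beta$ include a large deviation principle [LS1], central limit theorems [LS2, BBNY], the existence of subsequential limits [AS], and DLR equations and translation invariance for such limits [Le]. They do not show that the limit is unique.

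Screening has been proved for several Coulomb systems at weak coupling by cluster expansions [BF, Im, Ya]. Very recently, Boursier and Leblé [BL] established the existence of a fluid phase for the planar plasma. We have not been able to compare their statements with ours in detail, and we claim no priority for convergence or decay of correlations at small $\beta$. For $\beta=2$, the exact spectral gap was found by Suzuki [Su].

In this paper we solve both problems on the whole interval $0<\beta\le2$, without any expansion. The rescaled gas converges at every bulk point to one process $P=P_\beta$ of unit intensity (Theorems 4.3 and 4.6). For smooth observables $F,G$ localized at distance $d$ from each other,

$$
|\operatorname{Cov}_P(F,G)|\le \frac{e}{\kappa^{2}}\,(1+\kappa d)\,e^{-\kappa d}\,\mathcal E(F)^{1/2}\mathcal E(G)^{1/2},\qquad \kappa:=\sqrt{2\pi\beta}, \tag{1.2}
$$

where $\mathcal E$ is the gradient Dirichlet form of $P$ (Theorem 4.4). The number $1/\kappa$ is the screening length of Debye–Hückel theory. Moreover, $P$ is the unique minimizer of the free energy of [LS1] (Theorem 4.7), which is the planar counterpart of the theorem of [EHL]. The case $\beta>2$ is not treated.

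Our starting point is an idea of Albeverio, Daletskii, Kondratiev and Lytvynov [ADKL]. They realize a one-form over a configuration space as a function of a configuration with one distinguished particle. Their Weitzenböck formula then separates the Laplacian into a nonnegative part and a curvature term, which contains the Hessian of the energy. For the Coulomb gas this Hessian has no sign and decays only like $|z_i-z_j|^{-2}$.

We use $(0,1)$-forms instead. Their curvature term involves only the complex Hessian, which is diagonal away from collisions. After the Vandermonde determinant is factored out, the contribution of collisions is nonnegative exactly when $\beta\le2$. A form can therefore be estimated with an exponential weight in the position of its distinguished particle.

Section 2 fixes the spaces of functions and forms.

Section 3 contains the two main estimates. The first is a spectral gap which does not require the external potential to be subharmonic. It is what allows us to change the potential near the edge of the droplet. Its reduction to a two-particle problem follows a familiar pattern [Kn, KL, ALOV], and we solve that problem by counting negative squares. The second is a covariance bound. It combines the Weitzenböck formula with the representation of covariances of [HS] and with weights of Agmon type [Ag]; see [Ch] for such estimates in one complex variable.

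In Section 4 we apply these estimates to the measures (1.1).

## 2 Functions and forms over the configuration space

Throughout, $0<\beta\le2$ and $\alpha:=2-\beta\in[0,2)$. We write $\Delta=4\partial\bar\partial$, $\langle z\rangle:=(1+|z|^2)^{1/2}$ and $D_r:=\{|z|\le r\}$. Configurations are integer-valued Radon measures, $\Gamma$ carries the vague topology, and $\gamma(f):=\sum_{x\in\gamma}f(x)$.

Let $\mathcal C$ be the algebra of real functions

$$F(\gamma)=g(\gamma(f_1),\dots,\gamma(f_l)),$$

where the $f_j\in C_0^\infty(\mathbb C)$ are real, and $g$ is smooth with all derivatives of polynomial growth. We call $F$ *localized* in a compact set $\Lambda$ if the $f_j$ are supported in $\Lambda$. The function $|\nabla F|^2:=\sum_{x\in\gamma}|\nabla_xF|^2$ again belongs to $\mathcal C$. The quantity

$$|F|_n:=\sup\{|F(\gamma)|+|\nabla F|(\gamma):\ \gamma(\mathbb C)\le n\}$$

grows at most polynomially in $n$.

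For $n\ge2$ and an external potential $V$, let

$$\mu_n^V:=Z^{-1}|J|^\beta e^{-\sum_iV(z_i)}\,dz_1\cdots dz_n,\qquad J:=\prod_{i<j}(z_i-z_j),$$

and let $E_n^V$ be the corresponding expectation. If $\rho$ is the intensity of $\mu_{n+1}^V$, then

$$
E_{n+1}^V\sum_{y\in\gamma}f(y)F(\gamma\setminus y)=\int f(y)\rho(y)\,E_n^{V_y}F\,dy,\qquad V_y:=V-\beta\log|\cdot-y|. \tag{2.1}
$$

This is the fixed-particle-number form of the Mecke type identity used in [ADKL].

For $K\ge0$, let $\mathcal V_n(K)$ be the set of continuous functions $V:\mathbb C\to\mathbb R$ such that

1. $V-(\beta(n-1)+4)\log\langle z\rangle$ has a finite limit at infinity;
2. $|V-4\log\langle z\rangle-\phi|\le K$ for some subharmonic function $\phi$.

This set is convex.

We put

$$
\varphi:=\log Z+\sum_iV(z_i)+\alpha\sum_{i<j}\log|z_i-z_j|,\qquad \mathcal H:=L^2(\mathbb C^n,e^{-\varphi}dz), \tag{2.2}
$$

and denote the scalar product and norm of $\mathcal H$ by $(\cdot,\cdot)$ and $\|\cdot\|$. The map $F\mapsto FJ$ is unitary from the symmetric functions in $L^2(\mu_n^V)$ onto the subspace $\mathcal H_a$ of antisymmetric functions. It commutes with each $\bar\partial_i$.

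A $(0,1)$-form is a family $(\omega_i)_{i\le n}$, and we regard $z_i$ as the distinguished particle of $\omega_i$. A function $\chi$ on $\mathbb C$ acts on forms by $\omega_i\mapsto\chi_i\omega_i$, where $\chi_i:=\chi(z_i)$.

## 3 Laplace operators

In this section $V\in\mathcal V_n(K)$ is fixed.

### 3.1 Spectral gap on functions

Fix distinct values of all variables except $z_i$. The weight $e^{-\varphi}$ is locally integrable in $z_i$ and comparable to $|z_i|^{-2n-2}$ at infinity. Hence the square-integrable entire functions of $z_i$ are the polynomials of degree at most $n-1$.

Let $\Pi_i$ be the orthogonal projection in $\mathcal H$ onto the functions which are polynomials of this degree in $z_i$, and let $R_i:=1-\Pi_i$.

**Lemma 3.1.** *For $f\in\mathcal H_a$ and $i\ne j$, we have $(R_if,R_jf)\ge0$.*

*Proof.* We take $i=1$, $j=2$ and fix distinct $z_3,\dots,z_n$. It suffices to work in

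$$L^2\big(\mathbb C^2,|z-w|^{-\alpha}a(z)a(w)\,dz\,dw\big),\qquad a(z):=e^{-V(z)}\prod_{i\ge3}|z-z_i|^{-\alpha}.$$

Let $T$ interchange $z$ and $w$, so that $\Pi_2=T\Pi_1T$. On the range of $\Pi_1$ consider the bounded Hermitian form $B(u,u'):=(u,Tu')$. We claim that any subspace on which $B$ is negative definite has dimension at most $\binom n2$.

Put $m:=n-1$ and $\Omega:=\mathbb C\setminus\{z_3,\dots,z_n\}$. An element of the range of $\Pi_1$ can be written as

$$u(z,w)=\sum_{j=0}^m(z-w)^ju_j(w).$$

The Gram matrix of the functions $(z-w)^j$, taken in the variable $z$, is positive definite and continuous in $w\in\Omega$. Therefore the elements with $v_j:=au_j\in C_0^\infty(\Omega)$ form a dense subspace, and it is enough to prove the claim there. For such $u$,

$$B(u,u)=\sum_{j,l}\iint(z-w)^j(\bar w-\bar z)^l|z-w|^{-\alpha}\,v_j(w)\overline{v_l(z)}\,dz\,dw.$$

Let $\nu:=m-\alpha/2$ and $c_j:=\prod_{i=j+1}^m(i-\alpha/2)>0$. Then

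$$\partial_w^{m-j}\bar\partial_z^{m-l}|z-w|^{2\nu}=(-1)^{m-j+l}c_jc_l\,(z-w)^j(\bar w-\bar z)^l|z-w|^{-\alpha}.$$

This holds in the sense of distributions, because all the derivatives involved are homogeneous of degree greater than $-2$. Integration by parts gives

$$
B(u,u)=(-1)^m\iint|z-w|^{2\nu}\,v(w)\overline{v(z)}\,dz\,dw,\qquad v:=\sum_jc_j^{-1}\partial^{m-j}v_j. \tag{3.1}
$$

Suppose that $v$ is orthogonal, with respect to Lebesgue measure, to all polynomials on $\mathbb R^2$ of degree less than $m$. These are $\binom n2$ linear conditions on $u$. Under them (3.1) is nonnegative, by the classical conditional positivity of power kernels [Mi].

Indeed, for $m-1<\nu<m$ there is $c>0$ such that

$$(-1)^mt^\nu=c\int_0^\infty\Big(e^{-\tau t}-\sum_{j<m}\frac{(-\tau t)^j}{j!}\Big)\tau^{-\nu-1}d\tau .$$

With $t=|z-w|^2$, the polynomial terms contribute zero and the Gaussian kernel is positive definite. The case $\nu=m$ follows by continuity. This proves the claim.

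Let $\mathcal A$ be the space of antisymmetric polynomials in $z,w$ of degree at most $m$ in each variable. Its elements are divisible by $z-w$, and $\langle z\rangle^{\beta+2n-4}a(z)$ is integrable, so they are square integrable. Thus $\mathcal A$ lies in the ranges of $\Pi_1$ and $\Pi_2$. It has dimension exactly $\binom n2$, and $T=-1$ on it.

So $B$ is negative definite on $\mathcal A$, and a vector orthogonal to $\mathcal A$ is also $B$-orthogonal to $\mathcal A$. The claim now gives $B(u,u)\ge0$ for every $u\perp\mathcal A$ in the range of $\Pi_1$.

Finally, let $Tf=-f$. We may assume $f\perp\mathcal A$, since $R_1$ and $R_2$ vanish on $\mathcal A$. Then $u:=\Pi_1f\perp\mathcal A$ and $\Pi_2f=-Tu$. Hence

$$(R_1f,R_2f)=\|f\|^2-2\|u\|^2-B(u,u)=\|f-u+Tu\|^2+B(u,u)\ge0.\qquad\blacksquare$$

**Theorem 3.2.** *Let $f\in\mathcal H_a$ have distributional derivatives $\bar\partial_if\in L^2_{\rm loc}(\mathbb C^n)$. Then*

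$$
\operatorname{dist}_{\mathcal H}(f,\mathbb CJ)^2\le e^{2K}\sum_i\|\langle z_i\rangle^2\bar\partial_if\|^2 . \tag{3.2}
$$

*Proof.* The bounded nonnegative operator $H:=\sum_iR_i$ preserves $\mathcal H_a$. By Lemma 3.1, $H^2\ge H$ there, so its spectrum does not meet $(0,1)$. Its kernel consists of the antisymmetric polynomials of degree at most $n-1$ in each variable, that is, of the multiples of $J$. Therefore

$$\operatorname{dist}(f,\mathbb CJ)^2\le\sum_i\|R_if\|^2 .$$

We recall Hörmander's theorem [H2, Theorem 4.4.2]: if $\phi_0$ is subharmonic on $\mathbb C$ and $\omega\in L^2(e^{-\phi_0})$, then $\bar\partial v=\omega$ has a solution with

$$\int|v|^2e^{-\phi_0}\langle z\rangle^{-4}dz\le\int|\omega|^2e^{-\phi_0}dz .$$

We may assume that the right side of (3.2) is finite. For almost every choice of the other variables, apply the theorem in $z_i$ with

$$\omega=\bar\partial_if,\qquad \phi_0=\phi+\alpha\sum_{j\ne i}\log|\cdot-z_j|.$$

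Then $f-v$ is entire and square integrable in $z_i$. The weights $e^{-\phi}\langle z\rangle^{-4}$ and $e^{-V}$ differ by a factor of at most $e^K$. Consequently $\|R_if\|^2\le e^{2K}\|\langle z_i\rangle^2\bar\partial_if\|^2$. ■

Comparing the $n$-particle measures directly would cost a factor $e^{2nK}$, which is too large for our purposes.

### 3.2 Weitzenböck formula and covariances

Let $\Lambda\subset\mathbb C$ be compact. We write $d(z):=\operatorname{dist}(z,\Lambda)$ and $\Lambda^r:=\{d\le r\}$. Expectations and covariances in this subsection refer to $\mu_n^V$.

**Theorem 3.3.** *Let $r,k>0$ and $0<\theta<1$ satisfy $\Lambda^r\subset D_1$ and $\delta:=e^{-\theta kr}\le\frac12$. Suppose that $V$ is $C^2$ and $\Delta V\ge k^2$ near $\Lambda^r$. Let $F\in\mathcal C$ be localized in $\Lambda$. Let either $G\in\mathcal C$, or $G=\gamma(w)$ with $w$ complex valued, continuous on the Riemann sphere, and $C^1$ near $\Lambda^r$. Then*

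$$
\begin{aligned}
|\operatorname{Cov}(F,G)|\le{}&\frac4{(1-\theta^2)k^2}\Big(E\sum_i|\bar\partial_iF|^2\Big)^{1/2}\Big(E\sum_{z_i\in\Lambda^r}e^{-2\theta kd(z_i)}|\bar\partial_iG|^2\Big)^{1/2}\\
&+\frac{2e^K\delta^{1/4}}{\sqrt{1-\theta^2}}\,|F|_n\,\sup_{\mathbb C^n}|G| .
\end{aligned}\tag{3.3}
$$

*Proof.* By uniform approximation, using convolution near $\Lambda^r$, we may assume that $w$ and $V-(\beta(n-1)+4)\log\langle z\rangle$ are smooth on the sphere. Put $f:=(F-EF)J$ and $g:=GJ$. Then $f\perp J$ and $\operatorname{Cov}(F,G)=(g,f)$.

*Step 1: regularization.* Let

$$s_{ij}:=\log\frac{|z_i-z_j|}{\langle z_i\rangle\langle z_j\rangle}\le0$$

be the logarithm of the chordal distance. Choose a smooth convex function $\ell_\varepsilon$ which is constant near $-\infty$, equals $t$ for $t\ge-1/\varepsilon$, and satisfies $\ell_\varepsilon''\le\varepsilon$. Set

$$\varphi_\varepsilon:=\varphi+\alpha\sum_{i<j}\big(\ell_\varepsilon(s_{ij})-s_{ij}\big).$$

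Then $\varphi_\varepsilon\ge\varphi$, with equality outside a shrinking neighbourhood of the diagonals. Also, $\varphi_\varepsilon$ is locally bounded above, uniformly in $\varepsilon$. A subscript $\varepsilon$ will refer to the weight $e^{-\varphi_\varepsilon}$.

The function $\varphi_\varepsilon-(2n+2)\sum_i\log\langle z_i\rangle$ is smooth on $(\mathbb{CP}^1)^n$. Thus $\|\cdot\|_\varepsilon$ is the $L^2$-norm of a smooth Hermitian metric on the line bundle $\mathcal O(n-1)^{\boxtimes n}$, and $f,g$ are smooth sections of this bundle.

Put $\bar\partial_j^*:=-\partial_j+\partial_j\varphi_\varepsilon$ and $\lambda:=\delta^{1/2}$. On the compact manifold $(\mathbb{CP}^1)^n$, the elliptic equation

$$
\lambda u+\sum_j\bar\partial_j^*X_j=g,\qquad X_j:=\langle z_j\rangle^4\bar\partial_ju, \tag{3.4}
$$

has a unique solution $u=u_\varepsilon$. It is smooth and antisymmetric. Testing (3.4) with $u$ gives

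$$
\|u\|_\varepsilon\le\frac{\|g\|}\lambda,\qquad \sum_j\|\langle z_j\rangle^2\bar\partial_ju\|_\varepsilon^2\le\frac{\|g\|^2}{4\lambda}. \tag{3.5}
$$

Testing with $f$ gives

$$
(g,f)_\varepsilon=\lambda(u,f)_\varepsilon+\sum_j(X_j,\bar\partial_jf)_\varepsilon . \tag{3.6}
$$

*Step 2: the localized Weitzenböck formula.* Let $\chi:=(e^{-\theta kd}-\delta)_+$ and $Y_i:=\chi_i^2X_i$. The function $\chi$ is Lipschitz and supported in $\Lambda^r$. Since $[\bar\partial_i,\bar\partial_j^*]=\bar\partial_i\partial_j\varphi_\varepsilon$, integration by parts on the spheres yields

$$
\sum_{i,j}(\bar\partial_j^*X_j,\bar\partial_i^*Y_i)_\varepsilon=\sum_{i,j}(\bar\partial_iX_j,\bar\partial_jY_i)_\varepsilon+\sum_{i,j}\big((\bar\partial_i\partial_j\varphi_\varepsilon)X_j,Y_i\big)_\varepsilon . \tag{3.7}
$$

Consider the first sum on the right. For $i\ne j$ its integrand is

$$\chi_i^2\langle z_i\rangle^4\langle z_j\rangle^4|\bar\partial_i\bar\partial_ju|^2\ge0.$$

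For $i=j$ the real part of the integrand is $|\bar\partial_i(\chi_iX_i)|^2-|\bar\partial\chi(z_i)|^2|X_i|^2$.

For the second sum we compute, off the diagonals,

$$\bar\partial_i\partial_j\varphi_\varepsilon=\mathbf 1_{i=j}\Big(\tfrac14\Delta V(z_i)+\tfrac\alpha2\langle z_i\rangle^{-4}\sum_{l\ne i}\big(1-\ell_\varepsilon'(s_{il})\big)\Big)+\alpha\sum_{p<q}\ell_\varepsilon''(s_{pq})\,\bar\partial_is_{pq}\,\partial_js_{pq}.$$

The terms containing $1-\ell_\varepsilon'$ are nonnegative. Fix a pair $p<q$, and put $A_p:=X_p\partial_ps_{pq}$ and $A_q:=X_q\partial_qs_{pq}$. The real part of the contribution of this pair is

$$\alpha\ell_\varepsilon''(s_{pq})\Big(|\chi_pA_p+\chi_qA_q|^2+(\chi_p-\chi_q)^2\operatorname{Re}A_p\overline{A_q}\Big).$$

We have $|\partial_ps_{pq}|\le\frac12e^{-s_{pq}}\langle z_p\rangle^{-2}$, and $|\chi_p-\chi_q|\le Le^{s_{pq}}$ with $L$ independent of $\varepsilon$. The contribution is therefore at least

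$$-\varepsilon L^2\langle z_p\rangle^2|\bar\partial_pu|\,\langle z_q\rangle^2|\bar\partial_qu|.$$

By (3.5), the sum of the integrals of these terms is $O(\varepsilon)$, all other parameters being fixed.

Now test (3.4) with $\sum_i\bar\partial_i^*Y_i$. The term $\lambda\sum_i(\bar\partial_iu,Y_i)_\varepsilon$ is nonnegative. Hence (3.7) gives

$$
\sum_i\int\Big(\tfrac{k^2}4\chi^2-|\bar\partial\chi|^2\Big)(z_i)\,|X_i|^2e^{-\varphi_\varepsilon}dz\le\operatorname{Re}\sum_i(\bar\partial_ig,Y_i)_\varepsilon+O(\varepsilon). \tag{3.8}
$$

Almost everywhere,

$$|\bar\partial\chi|^2\le\tfrac14\theta^2k^2(\chi+\delta)^2\mathbf 1_{\Lambda^r}\le\tfrac14k^2\big(\theta^2\chi^2+2\delta\mathbf 1_{\Lambda^r}\big).$$

Since $\langle z\rangle^4\le4$ on $\Lambda^r$, (3.5) gives $\sum_i\|\mathbf 1_{\Lambda^r}(z_i)X_i\|_\varepsilon^2\le\|g\|^2/\lambda$. Put

$$x^2:=\sum_i\|\chi_iX_i\|_\varepsilon^2,\qquad b^2:=\sum_i\|\chi_i\bar\partial_ig\|^2.$$

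Then (3.8) implies $(1-\theta^2)x^2\le4k^{-2}bx+2\delta^{1/2}\|g\|^2+O(\varepsilon)$, and so

$$
x\le\frac{4b}{(1-\theta^2)k^2}+\frac{\sqrt2\,\delta^{1/4}\|g\|}{\sqrt{1-\theta^2}}+O(\varepsilon^{1/2}). \tag{3.9}
$$

The derivative $\bar\partial_jf$ vanishes unless $z_j\in\Lambda$, and $\chi=1-\delta$ on $\Lambda$. Thus

$$
\Big|\sum_j(X_j,\bar\partial_jf)_\varepsilon\Big|\le\frac x{1-\delta}\Big(E\sum_j|\bar\partial_jF|^2\Big)^{1/2}. \tag{3.10}
$$

*Step 3: removal of the regularization.* By (3.5), $u_\varepsilon$ and $\bar\partial_ju_\varepsilon$ are bounded in $L^2_{\rm loc}(\mathbb C^n)$. Along a subsequence they converge weakly there to $u_0$ and $\bar\partial_ju_0$. Moreover, $u_\varepsilon e^{-\varphi_\varepsilon/2}\to u_0e^{-\varphi/2}$ weakly in $L^2(\mathbb C^n)$. By lower semicontinuity, $u_0\in\mathcal H_a$ satisfies (3.5) with the weight $e^{-\varphi}$.

Since $fe^{-\varphi_\varepsilon/2}$ converges strongly and $f\perp J$, Theorem 3.2 gives

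$$
\lim\lambda|(u_\varepsilon,f)_\varepsilon|=\lambda|(u_0,f)|\le\tfrac12e^K\delta^{1/4}\|g\|\,\|f\|. \tag{3.11}
$$

Insert (3.9)–(3.11) into (3.6). Using $\chi/(1-\delta)\le e^{-\theta kd}\mathbf 1_{\Lambda^r}$ and $\sum_j|\bar\partial_jF|^2=\frac14|\nabla F|^2$, we obtain (3.3). ■

## 4 Coulomb gases

From now on $K:=\log^2N$. The symbol $O(N^{-\infty})$ denotes a quantity bounded by $C_pN^{-p}$ for every $p$, with constants independent of the observables. If $r$ and $\theta$ are fixed and $k\ge c\sqrt N$, the factor $e^K\delta^{1/4}$ in (3.3) is $O(N^{-\infty})$.

### 4.1 Confining potentials

We call $Q:\mathbb C\to\mathbb R$ *confining* if it is locally Lipschitz and

$$\liminf_{z\to\infty}Q(z)/\log|z|>1.$$

Its equilibrium measure $\sigma$ is a probability measure with compact support $S$, the droplet. For a suitable constant $c$, the function

$$\check Q(z):=\int\log|z-w|\,\sigma(dw)+c$$

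is continuous, satisfies $\check Q\le Q$, and equals $Q$ on $S$ [ST, Chapter I].

The next lemma replaces a confining potential by an element of $\mathcal V_n(K)$. The use of the maximum principle in its proof is standard; compare [Am, Th].

**Lemma 4.1.** *Let $Q$ be confining and $n\in\{N,N+1\}$. Let $V=\beta NQ$, or $V=\beta NQ-\beta\log|\cdot-y|$ with $|y|\le1$. For large $N$ there is $V'\in\mathcal V_n(K)$ such that:*

1. *$V'=V$ on $S$, or on $S\cap\{|z-y|\ge\frac1{10}\}$ in the second case;*
2. *$|V'-(\beta(n-1)+4)\log\langle z\rangle|\le CN$;*
3. *the total variation distance between $\mu_n^V$ and $\mu_n^{V'}$ is $O(N^{-\infty})$.*

*The constants are uniform in $y$ and under translations of $Q$ by vectors of length at most one.*

*Proof.* Put $\phi:=\beta(n-1)\check Q$ and $\zeta:=V-\phi-4\log\langle z\rangle$. Since $Q-\check Q\ge\max(0,c\log\langle z\rangle-C)$, for large $N$ we have $\zeta\ge-C$, and $\zeta\to\infty$ at infinity. Also $\zeta\le C$ on the set in assertion 1. Therefore

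$$V':=\phi+4\log\langle z\rangle+\min(\zeta,K)$$

belongs to $\mathcal V_n(K)$ and satisfies assertions 1 and 2.

Let $p$ be a polynomial of degree $n-1$. The function $\beta\log|p|-\phi$ is subharmonic off $S$ and bounded near infinity, so it attains its supremum at some $z\in S$.

One of the annuli $\{1\le N|w-z|\le2\}$ and $\{4\le N|w-z|\le5\}$ has distance at least $1/N$ from $y$. On that annulus $V\le\phi(z)+2\log N+C$. The sub-mean value inequality for $|p|^\beta$ gives

$$\sup_{\mathbb C}|p|^\beta e^{-\phi}\le CN^4\int|p|^\beta e^{-V}dz\le CN^4\int|p|^\beta e^{-V'}dz.$$

Take $p(z)=\prod_{j\ge2}(z-z_j)$. Under $\mu_n^{V'}$, the conditional density of $z_1$ is then at most $CN^4e^{-K}\langle z_1\rangle^{-4}$ on $\{\zeta>K\}$. So this set contains a particle with probability at most $CN^5e^{-K}$.

Finally, $d\mu_n^V/d\mu_n^{V'}$ is proportional to a function with values in $[0,1]$ which equals $1$ when there is no such particle. This proves assertion 3. ■

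**Lemma 4.2.** *Let $V_0,V_1$ be as in Lemma 4.1, with the same $n$, and fix $0<r\le\frac1{10}$. Suppose that on $D_{3r}$ we have $V_j'=V_j$, $V_j\in C^2$ and $\Delta V_j\ge k^2:=\pi\beta N$. Suppose also that*

$$V_1-V_0=\operatorname{Re}h+U\quad\text{on }D_{3r},$$

*where $h$ is holomorphic and $|h|\le CN$. Let $E_t$ be the expectation for the potential $(1-t)V_0'+tV_1'$. If $F\in\mathcal C$ is localized in $\Lambda\subset D_r$, then, uniformly in $t\in[0,1]$,*

$$
\Big|\frac d{dt}E_tF\Big|\le\frac CN\big(E_t|\nabla F|^2\big)^{1/2}\Big(E_t\sum_{z_i\in D_{2r}}e^{-kd(z_i)}|\nabla U(z_i)|^2\Big)^{1/2}+O(N^{-\infty})|F|_n. \tag{4.1}
$$

*In particular, if $U=0$, then $E_n^{V_1}F-E_n^{V_0}F=O(N^{-\infty})|F|_n$.*

*Proof.* Let $\psi$ be a smooth cutoff, equal to $1$ near $D_{2r}$ and supported in the interior of $D_{3r}$. Put

$$w:=V_1'-V_0'+i\psi\operatorname{Im}h.$$

Then $w$ is continuous on the sphere, $|w|\le CN$, and $\bar\partial w=\bar\partial U$ near $D_{2r}$. Since $F$ is real,

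$$\frac d{dt}E_tF=-\operatorname{Re}\operatorname{Cov}_t(F,\gamma(w)).$$

The set $\mathcal V_n(K)$ is convex, so Theorem 3.3 with $\theta=\frac12$ gives (4.1). The last assertion follows by integration in $t$ and Lemma 4.1. ■

### 4.2 The quadratic potential

Let $Q_0(z):=\pi|z|^2/2$. Its equilibrium measure is Lebesgue measure on the disc of area one, whose radius exceeds $\frac12$. We will use the law of large numbers: under (1.1), $\gamma/N$ converges weakly in probability to the equilibrium measure (see [Se]).

Put $P_n:=\mu_n^{\beta Q_0}$, and write $P_n(F)$ for the expectation. The substitution $x=\sqrt Nz$ transforms $P_n$ into $\mu_n^{\beta NQ_0}$. It changes $|F|_n$ by a factor of at most $\sqrt N$, which is absorbed in $O(N^{-\infty})$.

**Theorem 4.3.** *The measures $P_N$ converge weakly to a probability measure $P$ on $\Gamma$. It is invariant under translations and rotations and has intensity one. If $F\in\mathcal C$ is localized in $D_{\sqrt N/10}$, then for every $p$*

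$$
|P_N(F)-P(F)|\le C_p\sum_{M\ge N}M^{-p}|F|_{M+1}. \tag{4.2}
$$

*Proof.* We work in the variable $z$, with $V=\beta NQ_0$, $\Lambda=D_{1/10}$ and $r=\frac1{10}$. Choose a nonzero smooth $f\ge0$ supported in $\{\frac25\le|y|\le\frac12\}$, and put $G:=\gamma(f)$. For this $G$ the first term in (3.3) vanishes. Theorem 3.3 and Lemma 4.1 therefore give

$$E_{n}^V(FG)=E_n^VF\cdot E_n^VG+O(N^{-\infty})|F|_{n},\qquad n=N+1.$$

On the other hand, (2.1) gives

$$E_{N+1}^V(FG)=\int f(y)\rho(y)\,E_N^{V_y}F\,dy.$$

On $D_{3r}$, the difference $V_y-V$ is the real part of a branch of $-\beta\log(y-z)$. By Lemma 4.2,

$$E_N^{V_y}F=E_N^VF+O(N^{-\infty})|F|_N$$

uniformly in $y$. Also $\int f\rho\,dy=E_{N+1}^VG\ge1$ for large $N$, by the law of large numbers. Comparing the two expressions, we obtain

$$
P_{N+1}(F)-P_N(F)=O(N^{-\infty})|F|_{N+1}. \tag{4.3}
$$

Hence $P_N(F)$ converges for every $F\in\mathcal C$. The choice $F=\gamma(f)$ gives tightness. The choice $F=e^{-\gamma(f)}$, $f\ge0$, shows that there is only one limit point $P$. Since $F^2\in\mathcal C$, each $F\in\mathcal C$ is uniformly integrable, and $P_N(F)\to P(F)$. Summing (4.3) gives (4.2).

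Rotation invariance is inherited from $P_N$. A translation by a fixed vector $a$ replaces $V$ by $\beta NQ_0(\cdot+a/\sqrt N)$, which differs from $V$ by an affine function. By Lemma 4.2, this does not change the limit.

To find the intensity, take $f\in C_0^\infty$ supported in $D_{1/10}$, and apply (4.2) to $\gamma(f(\cdot/\sqrt N))$. The law of large numbers shows that the intensity is one. ■

We put $\mathcal E(F):=P(|\nabla F|^2)$ and recall that $\kappa^2=2\pi\beta$.

**Theorem 4.4.** *If $F,G\in\mathcal C$ are localized in sets at distance $d$ from each other, then (1.2) holds. Furthermore,*

$$
\operatorname{Var}_PF\le\kappa^{-2}\mathcal E(F),\qquad F\in\mathcal C, \tag{4.4}
$$

*and the constant $\kappa^{-2}$ is optimal.*

*Proof.* Apply Theorem 3.3 to $F(\sqrt N\,\cdot)$ and $G(\sqrt N\,\cdot)$, with the potential $(\beta NQ_0)'$, $k=\kappa\sqrt N$ and $r=\frac1{10}$. Let $N\to\infty$, using Lemma 4.1 and Theorem 4.3. For every $0<\theta<1$ we get

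$$|\operatorname{Cov}_P(F,G)|\le\frac{e^{-\theta\kappa d}}{(1-\theta^2)\kappa^2}\,\mathcal E(F)^{1/2}\mathcal E(G)^{1/2}.$$

Letting $\theta\to0$ gives (4.4) and the case $d=0$ of (1.2). For $d>0$, take $\theta=\kappa d/(1+\kappa d)$.

For optimality, let $f\ne0$ be smooth and supported in $D_{1/10}$, and put

$$\xi_N:=\gamma(f(\cdot/\sqrt N))-N\int f\,dz.$$

By the central limit theorem of [LS2, BBNY], the law of $\xi_N$ under $P_N$ converges to a Gaussian law of variance $\kappa^{-2}\int|\nabla f|^2dz$. Applying (4.2) to $\cos t\xi_N$ and $\sin t\xi_N$ shows that the same holds under $P$. Thus

$$\liminf_{N\to\infty}\operatorname{Var}_P\xi_N\ge\kappa^{-2}\int|\nabla f|^2dz,$$

while $\mathcal E(\xi_N)=\int|\nabla f|^2dz$. ■

Since $\mathcal C$ is dense in $L^2(P)$, the measure $P$ is mixing. At the price of a smaller rate, we also obtain a pointwise estimate.

**Corollary 4.5.** *The process $P$ has no multiple points. It has a pair correlation function $g$, and $|g(x)-1|\le Ce^{-\kappa|x|/6}$ for $|x|\ge2$.*

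*Proof.* As a function of one particle, the density of $P_N$ has the form $e^u$ with $\Delta u\ge-\kappa^2$. Hence $(\Delta+\kappa^2)e^u\ge0$ in the sense of distributions. This inequality passes to the second factorial moment measures, and by Theorem 4.3 to their limit.

So the reduced second factorial moment measure $g$ of $P$ is radial and satisfies $(\Delta+\kappa^2)g\ge0$. In particular $\Delta g$ is a measure, and therefore $g$ is a locally integrable function. This excludes multiple points.

By stationarity and the Schwarz inequality, the integrals of $g$ over discs of radius two are uniformly bounded. Testing $(\Delta+\kappa^2)g$ with a bump function shows that $|\Delta g|$ has uniformly bounded mass on unit discs. By radial symmetry, $sg'(s)$ has variation $O(R)$ on $[R,R+1]$ for $R\ge1$. Its integral against a bump function on that interval is also $O(R)$. Hence $g$ is uniformly Lipschitz on $\{|x|\ge1\}$.

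Now apply (1.2) to the linear statistics of approximate identities of radius $\varepsilon<\frac12$ at $0$ and at $x$. This gives

$$|g(x)-1|\le C\varepsilon+C\varepsilon^{-4}|x|e^{-\kappa|x|}.$$

It remains to take $\varepsilon=\frac12e^{-\kappa|x|/6}$. ■

### 4.3 General potentials

We will use the observables

$$
F=e^{-\gamma(f)},\qquad 0\le f\in C_0^\infty(\mathbb C). \tag{4.5}
$$

Since $|\nabla f|^2\le Cf$, the gradient of $F$ and the operator norm of its Hessian are bounded independently of the number of particles.

**Theorem 4.6.** *Let $Q$ be confining, and let $z_0$ be an interior point of its droplet. Suppose that $Q$ is $C^3$ near $z_0$ and $\Delta Q(z_0)>0$. Then, under (1.1), the configuration*

$$\Big\{\sqrt{N\Delta Q(z_0)/2\pi}\;(z_i-z_0):\ i=1,\dots,N\Big\}$$

*converges in law to $P$.*

*Proof.* After a translation and a dilation, $z_0=0$ and $\Delta Q(0)=2\pi$. The second-order Taylor polynomial of $Q-Q_0$ at the origin is then harmonic. So, for small fixed $r$, Lemma 4.2 applies with $n=N$, $V_0=\beta NQ_0$, $V_1=\beta NQ$ and $|\nabla U(z)|\le CN|z|^2$. It gives

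$$
\Big|\frac d{dt}E_tF\Big|\le C\big(E_t|\nabla F|^2\big)^{1/2}\Big(E_t\sum_{z_i\in D_{2r}}|z_i|^4e^{-kd(z_i)}\Big)^{1/2}+O(N^{-\infty})|F|_N. \tag{4.6}
$$

Fix $0<\varepsilon<r/2$. Below, $C$ does not depend on $\varepsilon$, and $N$ is large depending on $\varepsilon$.

We first bound the number of particles near the origin. Take $F=\gamma(\psi(\cdot/\varepsilon))$ and $\Lambda=D_{2\varepsilon}$, where $\psi$ is smooth and $\mathbf 1_{D_1}\le\psi\le\mathbf 1_{D_2}$. Then $|\nabla F|^2\le CN\varepsilon^{-2}$, and the sum in (4.6) is at most $CN\varepsilon^4$. Hence $|\frac d{dt}E_tF|\le CN\varepsilon$. By the law of large numbers, $E_0F\le CN\varepsilon^2$. Therefore

$$
\sup_{0\le t\le1}E_t\,\gamma(D_\varepsilon)\le CN\varepsilon. \tag{4.7}
$$

Next, let $F$ be as in (4.5), and apply (4.6) to $F_N:=F(\sqrt N\,\cdot)$ with $\Lambda=D_{C/\sqrt N}$. We have $|\nabla F_N|^2\le CN$. The function $|z|^4e^{-kd(z)}$ is at most $CN^{-2}$ everywhere, and it is $O(N^{-\infty})$ outside $D_\varepsilon$. By (4.7), the expectation of the sum in (4.6) is at most $C\varepsilon/N$. Thus

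$$\limsup_{N\to\infty}|E_1F_N-E_0F_N|\le C\sqrt\varepsilon .$$

Since $\varepsilon$ is arbitrary, Lemma 4.1 and Theorem 4.3 give $E_N^{\beta NQ}F_N\to P(F)$. Convergence of these Laplace functionals implies convergence in law. ■

### 4.4 The free energy

Let $\mathcal F_\beta$ be the free energy of Leblé and Serfaty [LS1]. It is defined on stationary point processes of unit intensity as $\beta/2$ times the renormalized energy, plus the specific entropy relative to the Poisson process. It is invariant under rotations and attains its minimum.

We need their large deviation principle only for $Q_0$, whose droplet $S$ has area one. The *tagged empirical field* of $\gamma$ is the law of $(z,\gamma-\sqrt Nz)$, with $z$ uniform on $S$. By [LS1, Theorem 1], under $P_N$ this field satisfies a large deviation principle at speed $N$. The rate function at a measure $dz\,P^z(d\gamma)$, with each $P^z$ stationary of unit intensity, is

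$$\int_S\big(\mathcal F_\beta(P^z)-\min\mathcal F_\beta\big)\,dz .$$

**Theorem 4.7.** *The measure $P$ is the only minimizer of $\mathcal F_\beta$.*

*Proof.* Let $F$ be as in (4.5). Let $\psi$ be a smooth radial probability density supported in $\{0<|z|<\frac1{20}\}$, and put

$$\Phi(\gamma):=\int\psi(x/\sqrt N)\,F\Big(\frac{\bar x}{|x|}(\gamma-x)\Big)dx .$$

This function is bounded and invariant under rotations of $\gamma$. By Theorem 4.3, $P_N(\Phi)/N\to P(F)$. A given particle affects the integrand only for $x$ in a disc of fixed radius. Hence $|\nabla\Phi|^2\le CN$, and the Hessian of $\Phi$ has operator norm at most $C$.

Let $\varphi$ be given by (2.2) with $n=N$ and $V=\beta Q_0=\kappa^2|x|^2/4$. There is $t_0>0$, independent of $N$, such that

$$\varphi-t\Phi-\frac{\kappa^2}8\sum_i|x_i|^2$$

is plurisubharmonic for $|t|\le t_0$. For such weights, Hörmander's estimate [H1, §2.2] bounds the squared distance in $L^2(e^{-\varphi+t\Phi})$ from a function $g$ to the entire functions by $C\kappa^{-2}\sum_i\|\bar\partial_ig\|^2$, with $C$ absolute.

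We take $g=\Phi J$. The orthogonal projection onto entire functions commutes with permutations and with simultaneous rotations. The projection of $g$ is therefore antisymmetric and homogeneous of the same degree as $J$, so it is a multiple of $J$. The estimate thus bounds the variance of $\Phi$ under the tilted measure:

$$\frac{d^2}{dt^2}\log P_N(e^{t\Phi})\le CN,\qquad|t|\le t_0 .$$

By the exponential Chebyshev inequality, for each $\varepsilon>0$ there is $c>0$ such that, for large $N$,

$$
P_N\big(|\Phi/N-P(F)|\ge\varepsilon\big)\le2e^{-cN}. \tag{4.8}
$$

Now let $P'$ be a minimizer, and let $P^z$ be its image under the rotation by $z/|z|$. The rate function vanishes at $dz\,P^z(d\gamma)$.

The quantity $\Phi/N$ is the integral of the bounded continuous function $\psi(z)F(\bar z\gamma/|z|)$ against the tagged empirical field. The integral of the same function against $dz\,P^z(d\gamma)$ is $P'(F)$. The large deviation lower bound therefore gives

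$$P_N\big(|\Phi/N-P'(F)|<\varepsilon\big)\ge e^{-o(N)}.$$

Together with (4.8), this implies $|P'(F)-P(F)|\le2\varepsilon$. Hence $P'$ and $P$ have the same Laplace functional, and $P'=P$. ■

**Remark 4.8.** The restriction $\beta\le2$ enters Section 3 through the sign of $\alpha$. For $\beta>2$, the kernel in (3.1) needs more than $\binom n2$ moment conditions to be nonnegative, and the collision terms in (3.7) change sign. The method gives no information in that range.
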